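\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\e}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title[The Boltzmann equation with large random data]{The final period of decay for the Boltzmann equation with large random initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A statistically homogeneous gas has relative entropy proportional to its volume, so that in a large box it falls outside the perturbation theory of the Boltzmann equation. We study hard spheres on a torus of side $L$, starting from an arbitrary bounded smooth function of a Gaussian field with small correlation length $\e$. Neither the data nor their mean have to be near a Maxwellian. If $\log L\le c\e^{-3}$, we prove that with overwhelming probability there is a unique global solution, and that it converges to equilibrium in a weighted $L^\infty_{x,v}$ norm at the optimal rate $t^{-3/4}$, uniformly in $L$. If $\log L\ge C\e^{-3}$, there is no uniform rate. We also derive from the nonlinear equation Saffman's $t^{-3/2}$ law for the final period of decay of homogeneous turbulence, with its exact constant, together with the corresponding laws for heat and sound.
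\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A dilute gas of hard spheres is described by the Boltzmann equation
\begin{equation}\label{BE}
\partial_tF+v\cdot\nabla_xF=Q(F,F),\qquad F|_{t=0}=F_0.
\end{equation}
The unknown $F(t,x,v)\ge0$ depends on the time $t\geq0$, the velocity $v\in\R^3$ and the position $x\in\Omega=(\R/L\mathbb Z)^3$. The side $L\ge1$ is measured in mean free paths. The collision operator is $Q(f,g)=Q_+(f,g)-R[f]g$, with
\begin{align*}
Q_+(f,g)(v)&=\int_{\R^3}\int_{\Sp}|(v-u)\cdot\omega|f(u')g(v')\,d\omega du,\\
R[f](v)&=2\pi\int_{\R^3}|v-u|f(u)\,du,
\end{align*}
where $v'=v-[(v-u)\cdot\omega]\omega$ and $u'=u+[(v-u)\cdot\omega]\omega$.

Our initial data are random, with a translation invariant law. Fix $\varphi\in C_c^\infty(\{|x|<1/2\})$ with $\varphi\ge0$ and $\int\varphi^2=1$. Let $W$ be an $\R^n$-valued white noise on $\Omega$, and for $0<\e\le1/2$ put
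\[
\xi(x)=\e^{-3/2}\int\varphi\Big(\frac{x-y}{\e}\Big)W(dy).
\]
This is a smooth stationary Gaussian field with range of dependence $\e$, and each $\xi(x)$ is a standard Gaussian vector. We take
\begin{equation}\label{data}
F_0(x,v)=\Psi(\xi(x),v),
\end{equation}
where $\Psi\in C^1(\R^n\times\R^3)$ is any function such that
\begin{equation}\label{Psi}
\Psi\ge0,\qquad \Psi(\zeta,v)+|\nabla_{\zeta,v}\Psi(\zeta,v)|\le A_0e^{-a_0|v|^2}
\end{equation}
for some $A_0,a_0>0$. We choose the units and the frame so that the mean $G_0(v)=\E F_0(x,v)$ satisfies
\begin{equation}\label{norm}
\int_{\R^3}(1,v,|v|^2)(G_0-\mu)\,dv=0,\qquad \mu(v)=(2\pi)^{-3/2}e^{-|v|^2/2}.
\end{equation}
Unless $F_0\equiv\mu$, the expected entropy of $F_0$ relative to $\mu$ equals $L^3$ times a positive constant which does not depend on $\e$.

\medskip

For large data, DiPerna and Lions \cite{DL} constructed global renormalized solutions of \eqref{BE}. Non-uniqueness in this class was recently announced in \cite{OAI}. The convergence rates of Desvillettes and Villani \cite{DV} and of He, Jiang, Kim, Lee and Park \cite{HJKLP} require a priori bounds on the solution. Unconditional results are known near a Maxwellian, starting with Ukai \cite{Uk}; see also \cite{UY,Guo1,Guo2}. They are also known near spatially homogeneous solutions, by the work of Arkeryd, Esposito and Pulvirenti \cite{AEP} and its extensions \cite{GMM,GL}. Duan, Huang, Wang and Yang \cite{DHWY} allowed a large $L^\infty$ norm when the total relative entropy and an $L^1_xL^\infty_v$ norm are small; see \cite{DW,Cao} for further developments. Gallagher and Tristani \cite{GT} treated large boxes when the data have amplitude $O(1/L)$ and follow a smooth Navier--Stokes flow. In these results, either the smallness condition involves a quantity which grows with the volume, or the threshold depends on the box. For data with no prescribed behavior at spatial infinity, a local theory for non-cutoff kernels was given in \cite{AMUXY}, where the global problem is singled out as open.

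Statistically homogeneous data are, on the other hand, the classical setting of decaying turbulence. Batchelor and Townsend \cite{BT} described a final period of decay in which the nonlinear terms are neglected. Saffman \cite{Saf} found that in this period the kinetic energy per unit volume behaves like $t^{-3/2}$, with a coefficient fixed by the integral of the initial velocity correlation, when that integral is nonzero. Corrsin \cite{Cor} had obtained the same exponent for temperature fluctuations. These computations presuppose that the solution stays regular and that its large scales eventually evolve linearly. We know of no justification of them for the nonlinear Boltzmann equation.

We give such a justification for the data \eqref{data}, with no restriction on the size or shape of $\Psi$. We also determine, up to a constant factor in $\log L$, the largest box in which the gas relaxes uniformly in space.

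\medskip

To state the results, let $\jb v=(1+|v|^2)^{1/2}$ and
\[
w(v)=\jb v^4e^{a|v|^2},\qquad \|f\|_q=\sup_{v\in\R^3}w(v)\|f(\cdot,v)\|_{L^q(\Omega)},\quad q=2,\infty.
\]
The constant $a\in(0,1/4)$ depends only on $\Psi$ and is fixed in Lemma \ref{lemG}. By a \emph{solution} we mean a continuous function $F\ge0$ which satisfies \eqref{BE} along characteristics, and for which $\|F(t)\|_\infty$ is locally bounded in $t$. We write $\mu_\xi(v)$ for the Maxwellian with the same total mass, momentum and energy as $F_0$.

\begin{theorem}[Global Existence and Uniform Decay]\label{thm1}
Assume \eqref{Psi} and \eqref{norm}. There are positive constants $\e_0,c_0,C_0$, depending only on $\Psi$ and $\varphi$, with the following property. If
\begin{equation}\label{range}
0<\e\le\e_0,\qquad 1\le L\le\exp(c_0\e^{-3}),
\end{equation}
then on a translation invariant event $\A$ with $\Prob(\A)\ge1-\exp(-c_0\e^{-3})$ the problem \eqref{BE}, \eqref{data} has a unique global solution, and
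\begin{equation}\label{decay}
\|F(t)-\mu_\xi\|_\infty\le C_0(1+t)^{-3/4}e^{-c_0t/L^2},\qquad t\ge0.
\end{equation}
\end{theorem}

\begin{remark}
For example, $\Psi(\zeta,\cdot)$ may be the Maxwellian with density $\rho(\zeta)\ge0$, velocity $u(\zeta)$ and temperature $\theta(\zeta)$. Apart from the normalization \eqref{norm}, we need only that $\rho,u,\theta$ be bounded in $C^1$ and that $\inf\theta>0$. The Mach number and the temperature ratio are arbitrary, and most of the box may be empty at $t=0$.
\end{remark}

We next describe the asymptotics of the hydrodynamic fields
\[
U(t,x)=\int_{\R^3}\mathbf e(v)(F-\mu)\,dv\in\R\times\R^3\times\R,\qquad \mathbf e(v)=\Big(1,v,\frac{|v|^2-3}{\sqrt6}\Big).
\]
For $\omega\in\Sp$, let $\Pi_1(\omega),\dots,\Pi_4(\omega)$ be the orthogonal projections of $\R^5$ onto
\[
\{(0,m,0):m\perp\omega\},\quad \R(\sqrt2,0,-\sqrt3),\quad \R(\sqrt3,\sqrt5\,\omega,\sqrt2),\quad \R(\sqrt3,-\sqrt5\,\omega,\sqrt2).
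\]
These are the vortical mode, the thermal mode and the two acoustic modes. Their diffusion coefficients are the viscosity $\kappa_1$, the thermal diffusivity $\kappa_2$ and the sound attenuation $\kappa_3=\kappa_4$ of the gas; see Proposition \ref{propEP}. With $\hat U(k)=L^{-3/2}\int_\Omega Ue^{-ik\cdot x}dx$ for $k\in\frac{2\pi}L\mathbb Z^3$, the energy of the $j$-th mode per unit volume is
\[
\mathcal E_j(t)=L^{-3}\sum_{k\ne0}\big|\Pi_j(k/|k|)\hat U(t,k)\big|^2.
\]
In particular, $\mathcal E_1$ is the mean square of the solenoidal part of the momentum. The matrix $\mathcal C(y)=\E[U(0,\e y)\otimes U(0,0)]$, $|y|\le1$, depends on neither $\e$ nor $L$. We set
\[
\Sigma=\int_{|y|\le1}\mathcal C(y)\,dy,\qquad I_j=\frac1{4\pi}\int_{\Sp}\operatorname{tr}\big(\Pi_j(\omega)\Sigma\big)\,d\omega.
\]

\begin{theorem}[Final Period of Decay]\label{thm2}
For $j=1,\dots,4$, the solution of Theorem \ref{thm1} satisfies
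\begin{equation}\label{saffman}
\E\big[\mathcal E_j(t)\,\big|\,\A\big]=\frac{\e^3}{(8\pi\kappa_jt)^{3/2}}\big(I_j+o(1)\big)\qquad\text{as }\e\to0,
\end{equation}
uniformly for $L$ as in \eqref{range} and $\e^{-7}\le t\le\e L^2$.
\end{theorem}

\begin{remark}
Let $m(\zeta)=\int v\Psi(\zeta,v)dv$. Then
\[
\e^3I_1=\frac23\int_\Omega\E\big[m(\xi(x))\cdot m(\xi(0))\big]dx,
\]
so the case $j=1$ is Saffman's law. Its coefficient is read off from the initial data, although the first stage of the evolution is fully nonlinear. If $m$ is not constant, then $I_1>0$. Indeed, if $m_l$ is the component of $m$ of degree $l$ in its Hermite expansion, the integrand equals $\sum_{l\ge1}\varrho(x)^l\,\E|m_l(\xi(0))|^2$, where $\varrho\ge0$ is the correlation function of $\xi$. In this case the exponent $3/4$ in \eqref{decay} cannot be improved.
\end{remark}

The last theorem shows that the power $\e^{-3}$ in \eqref{range} is sharp.

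\begin{theorem}[Optimal Size of the Torus]\label{thm3}
Assume \eqref{Psi}, \eqref{norm}, and that $\zeta\mapsto\int\mathbf e(v)\Psi(\zeta,v)dv$ is not constant. Let $\varpi$ be a bounded function on $[0,\infty)$ which tends to $0$ at infinity. There are $\e_1,C_1>0$ such that, for $\e\le\e_1$ and $L\ge\exp(C_1\e^{-3})$, the following holds with probability at least $1-\exp(-\e^{-3})$. No global solution of \eqref{BE}, \eqref{data} satisfies
\begin{equation}\label{rate}
\|F(t)-M\|_\infty\le\varpi(t)\quad\text{for all }t\ge0
\end{equation}
with a function $M=M(v)$.
\end{theorem}

Theorem \ref{thm3} concerns uniform rates only. We do not decide whether the solution remains bounded in boxes of that size.

\medskip

Let us outline the proofs. In an initial layer, transport makes the velocity averages of the fluctuation small, although its amplitude stays large. As in \cite{DHWY}, smallness of velocity integrals is used to control the collision term. Here it comes from cancellation, and so we need a compactness property of $Q_+$. At the end of the layer, $F$ is close to $\mu$ in $L^\infty$.

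This alone gives no control which is uniform in $L$. At scale $L$ the Reynolds number of such a perturbation can be enormous. Even the linear flow amplifies the $L^\infty$ norm, because sound waves can focus; compare \cite{HZ}. We therefore use the randomness again at every later time. Consider the fields $\xi$ whose solutions have decayed like $s^{-3/4}$ for $s\le t$. On this set we prove that a local average of $F(t)$ is a Lipschitz function of $\xi\in L^2(\Omega)$, with constant $O(t^{-3/4})$. This is an $L^2$ estimate, which focusing does not affect. The set is translation invariant, so the conditional mean of the average is controlled by the conservation laws. Gaussian concentration then bounds the average itself, and a pointwise estimate carries the decay one step further in time.

Random data have been used to pass deterministic thresholds in dispersive equations, for instance in \cite{BuTz}. The combination of sensitivity estimates with functional inequalities is familiar from stochastic homogenization \cite{GNO}. It has been applied to reaction-diffusion equations with Gaussian data in \cite{CD,PY}, where a maximum principle is available.

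Section 2 collects the tools. Theorem \ref{thm1} is proved in Section 3, and Theorems \ref{thm2} and \ref{thm3} in Section 4. The proofs of two auxiliary lemmas are placed in the appendix.

\medskip

\noindent{\bf Notations.} The constants $C,c>0$ may depend on $\Psi$ and $\varphi$, but never on $\e$, $L$ or $t$. We write $D=\partial_t+v\cdot\nabla_x$ and $\bar g=L^{-3}\int_\Omega g\,dx$. Fourier coefficients are normalized as above, so $\|\hat g\|_{\ell^2}=\|g\|_{L^2(\Omega)}$. Functions on $\Omega$ are also viewed as periodic functions on $\R^3$. A sequence $g_n$ is \emph{weakly null} if $wg_n$ is bounded and tends to $0$ weakly-$*$ in $L^\infty$. Events are identified with Borel sets of fields $\xi\in C(\Omega;\R^n)$.

\section{Preliminaries}

The following local result is the hard sphere case of \cite[Proposition 2.1]{DHWY}. It is stated there on a fixed torus with the weight $\jb v^\beta\mu^{-1/2}$, $\beta>3$. One passes to that setting by considering the solution $L\lambda^3F(Lt/\lambda,Lx,\lambda v)$ with $\lambda=(4a)^{-1/2}$.

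\begin{proposition}[Local Existence \cite{DHWY}]\label{proploc}
Let $a>0$, and let $F_0\ge0$ be continuous with $\|F_0\|_\infty<\infty$. Then \eqref{BE} has a unique solution on an interval whose length depends only on $a$, $L$ and an upper bound for $\|F_0\|_\infty$. Hence a solution can be continued as long as $\|F(t)\|_\infty$ remains bounded.
\end{proposition}

Because of their Gaussian decay in $v$, solutions satisfy the local conservation laws of mass, momentum and energy. For hard spheres $Q_+(f,g)=Q_+(g,f)$. For a function $g(v)$ we define the seminorm
\[
\N(g)=\sup_v\jb v^{-1}|R[g](v)|+\sup_{|h|\le1/w}\ \sup_v\,w(v)|Q_+(g,h)(v)|.
\]
The next lemma is proved in the appendix. Its first part is a version of the gain estimate in the appendix of \cite{DHWY}.

\begin{lemma}\label{lemQ}
{\rm(i)} One has $wQ_+(w^{-1},w^{-1})\le C\jb v^{-1}$. For $q=2,\infty$,
\begin{equation}\label{bil}
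\|\jb vQ_+(f,g)\|_q\le C\|f\|_\infty\|g\|_q,\qquad \|R[g](\cdot,v)\|_{L^q(\Omega)}\le C\jb v\|g\|_q.
\end{equation}

{\rm(ii)} If $g_n(v)$ is weakly null, then $\N(g_n)\to0$.

{\rm(iii)} For each $\eta>0$ there is a finite set $\mathcal T_\eta\subset C_c^\infty(\R^3)$ such that
\[
\N(g)\le\eta+\max_{\psi\in\mathcal T_\eta}\Big|\int g\psi\,dv\Big|\qquad\text{whenever }|g|\le1/w.
\]
\end{lemma}

\begin{lemma}\label{lemG}
Let $G(t,v)$ be the spatially homogeneous solution with datum $G_0$. There is $a\in(0,1/4)$, fixed from now on, such that $\jb vw(\Psi+|\nabla\Psi|+G)\le C$ for all $t,\zeta,v$. Moreover $R[G(t)]\ge c\jb v$, and $\|G(t)-\mu\|_\infty\to0$ as $t\to\infty$.
\end{lemma}

\noindent{\bf Proof.} By \cite[Theorem 1]{GPV}, the Gaussian bound on $G_0$ gives $G(t,v)\le Ce^{-a_1|v|^2}$ for all $t\geq0$, with some $a_1>0$. Take $a<\min\{a_0,a_1,1/4\}$. Jensen's inequality gives $R[G]\ge2\pi|v|$. Also $R[G]\ge c$, since $G$ is bounded and has unit mass. It is classical that $h=G-\mu$ tends to $0$ in $L^1$ \cite{Ark}, so $\N(h(t))\to0$ by Lemma \ref{lemQ}(ii). Since
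\[
\partial_th+R[G]h=Q_+(h,G+\mu)-\mu R[h],
\]
we obtain $\|h(t)\|_\infty\le Ce^{-ct}+C\int_0^te^{-c(t-s)}\N(h(s))ds\to0$. $\hfill\Box$

\medskip

Put $\nu=R[\mu]$, $Kf=2Q_+(f,\mu)-\mu R[f]$ and $\LL=\nu-K$. Then $\nu$ is comparable to $\jb v$, and we set $\nu_0=\min\nu>0$. The perturbation $f=F-\mu$ solves $Df+\LL f=Q(f,f)$. By \eqref{bil}, for $q=2,\infty$,
\begin{gather}
\|\jb vKg\|_q\le C_K\|g\|_q,\label{K}\\
\big\|\nu^{-1}\big(Q(f,f)-Q(f',f')\big)\big\|_q\le C(\|f\|_\infty+\|f'\|_\infty)\|f-f'\|_q.\label{diff}
\end{gather}
Here and below, a prime on a function labels a second solution. We shall use the notation
\begin{gather*}
g^0(t,x,v)=e^{-\nu(v)t}g(0,x-tv,v),\\
\J h(t,x,v)=\int_0^te^{-\nu(v)(t-s)}h(s,x-(t-s)v,v)\,ds.
\end{gather*}
The equation $Dg+\LL g=h$ then reads $g=g^0+\J(Kg+h)$. Minkowski's inequality gives
\begin{equation}\label{J}
\|\J h(t)\|_q\le\min\Big\{\int_0^te^{-\nu_0(t-s)}\|h(s)\|_q\,ds,\ \ 2\sup_{s\le t}e^{-\frac{\nu_0}2(t-s)}\|h(s)/\nu\|_q\Big\}.
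\end{equation}

Let $H=L^2(\mu^{-1}dv)$ and $\bP g=\mu\,\mathbf e\cdot\int\mathbf eg\,dv$. On $H$ this is the orthogonal projection onto $\ker\LL$, which we identify with $\R^5$. Grad's kernel estimate for hard spheres \cite[Chapter 3]{Gla} gives $|Kg|\le C\mu^{1/2}\|g\|_H$. Since $w\le C\mu^{-1/2}$, it follows that
\begin{equation}\label{grad}
\|Kg\|_2\le C\|g\|_{L^2(\Omega;H)}.
\end{equation}
We also need the spectral decomposition of Ellis and Pinsky; see also \cite{UY} and the appendix of \cite{GT}.

\begin{proposition}[\cite{EP}]\label{propEP}
Let $S(t,k)=\exp(-t(ik\cdot v+\LL))$ on $H$. There are $r_0,c>0$ and $\kappa_1,\kappa_2,\kappa_3=\kappa_4>0$ such that, in operator norm and uniformly in $k\ne0$,
\[
S(t,k)=\mathbf 1_{|k|\le r_0}\sum_{j=1}^4e^{t\lambda_j(k)}\big(\Pi_j(k/|k|)\bP+O(|k|)\big)+O(e^{-ct}).
\]
Here $\lambda_j(k)=-i\alpha_j|k|-\kappa_j|k|^2+O(|k|^3)$ and $\operatorname{Re}\lambda_j(k)\le-c|k|^2$, with $\alpha_1=\alpha_2=0$ and $\alpha_3=-\alpha_4=\sqrt{5/3}$. Also $S(t,0)=\bP+O(e^{-ct})$.
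\end{proposition}

Define $S_0(t,0)=\bP$ and
\[
S_0(t,k)=\sum_{j=1}^4e^{-t(i\alpha_j|k|+\kappa_j|k|^2)}\Pi_j(k/|k|)\bP,\qquad k\ne0.
\]
Since $t|k|^3e^{-c|k|^2t}\le C|k|e^{-c|k|^2t/2}$, Proposition \ref{propEP} implies, for a small $c_*>0$ and all $k\in\R^3$,
\begin{equation}\label{SS0}
\|S(t,k)-S_0(t,k)\|\le C\Theta(t,k),\qquad \Theta(t,k):=\mathbf 1_{|k|\le1}|k|e^{-c_*|k|^2t}+e^{-c_*t}.
\end{equation}
We may also assume that
\begin{equation}\label{S0}
\|\partial_tS_0\|+|k|\,\|S_0\|\le C\Theta\ \ \text{for }|k|\le1,\qquad \|S_0\|+\|S\|\le C\Theta\ \ \text{for }|k|>1.
\end{equation}

The last tool is Gaussian concentration on a subset. Its proof is also in the appendix.

\begin{lemma}\label{lemC}
Let $\mathcal B$ be an event with $\Prob(\mathcal B)\ge1/2$. Suppose that $Z:\mathcal B\to\R$ satisfies $|Z(\xi)-Z(\xi')|\le\Lambda\|\xi-\xi'\|_{L^2(\Omega)}$ and $\E[\mathbf 1_{\mathcal B}Z]=0$. Then, for all $z>0$,
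\[
\E[\mathbf 1_{\mathcal B}Z^2]\le\Lambda^2\e^3,\qquad \Prob(\mathcal B\cap\{|Z|>z\})\le8\exp\Big(-\frac{z^2}{8\Lambda^2\e^3}\Big).
\]
\end{lemma}

\section{Global Estimates}

\subsection{The Initial Layer}

\begin{lemma}\label{lemlayer}
There is $M_0>0$ with the following property. For each $\delta_0\in(0,1)$ there are $T_0,C,c>0$, independent of $\e$ and $L$, such that with probability at least $1-CL^3e^{-c\e^{-3}}$ the solution exists on $[0,T_0]$ and
\begin{equation}\label{layer}
\sup_{t\le T_0}\|F(t)\|_\infty\le M_0,\qquad \|F(T_0)-\mu\|_\infty\le\delta_0.
\end{equation}
If the solutions generated by $\xi$ and $\xi'$ both satisfy \eqref{layer}, then
\begin{equation}\label{lip0}
\sup_{t\le T_0}\|F(t)-F'(t)\|_q\le C\|\xi-\xi'\|_{L^q(\Omega)},\qquad q=2,\infty.
\end{equation}
\end{lemma}

\noindent{\bf Proof.} Write $F=G+f^\flat+r$, where
\[
f^\flat(t,x,v)=\exp\Big(-\int_0^tR[G(s)](v)\,ds\Big)(F_0-G_0)(x-tv,v).
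\]
By Lemma \ref{lemG}, $\|\jb vf^\flat(t)\|_\infty\le Ce^{-ct}$. We can therefore fix $T_0\ge1$ so that $\|G(T_0)-\mu\|_\infty+\|f^\flat(T_0)\|_\infty\le\delta_0/2$ for every $\xi$. The remainder vanishes at $t=0$ and solves
\[
Dr+R[F]r=Q_+(f^\flat+r,\,2G+f^\flat+r)-R[f^\flat+r](G+f^\flat).
\]
Since $R[F]\ge0$ and $\jb vw(G+|f^\flat|)\le C$, we have, as long as $F$ exists,
\begin{equation}\label{r}
\|r(t)\|_\infty\le C\int_0^t(1+\|r(s)\|_\infty)\Big(\|r(s)\|_\infty+\sup_x\N(f^\flat(s,x,\cdot))\Big)ds.
\end{equation}
Let $0<\eta<1$ and $X_\psi(s,x)=\int f^\flat(s,x,v)\psi(v)dv$. Suppose that
\begin{equation}\label{X}
|X_\psi(s,x)|\le\eta\qquad\text{for all }\psi\in\mathcal T_\eta,\ s\in[\eta,T_0],\ x\in\Omega.
\end{equation}
By Lemma \ref{lemQ}, the supremum in \eqref{r} is then at most $C\eta+C\mathbf 1_{s\le\eta}$. Fix $\eta$ small, depending on $T_0$ and $\delta_0$. Gronwall's inequality gives $\|r(t)\|_\infty\le\delta_0/2$ for $t\le T_0$. By Proposition \ref{proploc} the solution exists on $[0,T_0]$, and \eqref{layer} holds.

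We now estimate the probability of \eqref{X}. The substitution $y=x-sv$ gives
\begin{gather*}
X_\psi(s,x)=s^{-3}\int_{\R^3}\Phi\Big(s,\xi(y),\frac{x-y}s\Big)dy,\\
\Phi(s,\zeta,v)=e^{-\int_0^sR[G(\tau)](v)d\tau}\big(\Psi(\zeta,v)-G_0(v)\big)\psi(v).
\end{gather*}
For $s\le T_0$, the function $\Phi$ is bounded, Lipschitz and compactly supported in $v$. So for $s\in[\eta,T_0]$, $X_\psi$ is Lipschitz in $(s,x)$ and in $\xi\in L^2(\Omega)$, with constants independent of $\e$ and of $L\ge1$. Consequently \eqref{X} follows if $|X_\psi|\le\eta/2$ on a deterministic set of at most $CL^3$ points $(s,x)$. Since $\E X_\psi=0$, Lemma \ref{lemC} shows that each of these conditions fails with probability at most $8e^{-c\e^{-3}}$.

Finally assume \eqref{layer}. From $DF+R[F]F=Q_+(F,F)$ and \eqref{bil} we get $\|\jb vF(t)\|_\infty\le C$ on $[0,T_0]$, and the same holds for $F'$. The difference $g=F-F'$ solves
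\[
Dg+R[F]g=Q_+(g,F+F')-R[g]F'.
\]
Hence $\|g(t)\|_q\le\|g(0)\|_q+C\int_0^t\|g(s)\|_qds$. As $\|g(0)\|_q\le C\|\xi-\xi'\|_{L^q}$, this proves \eqref{lip0}. $\hfill\Box$

\subsection{$L^2$ Estimates for Differences}

Set
\[
b(t)=\max\{(1+t)^{-3/4},L^{-3/2}\},\qquad \sigma=c_1L^{-2}.
\]
The function $b$ is nonincreasing, and $b(s)\le(1+t-s)^{3/4}b(t)$ for $s\le t$. From now on $k$ ranges over $\frac{2\pi}L\mathbb Z^3$. Nonzero frequencies satisfy $|k|\ge2\pi/L$. Comparing sums with integrals, we can fix $c_1\in(0,\nu_0/4]$ so that
\begin{equation}\label{ker}
\begin{aligned}
\sup_{k\ne0}\|S_0(t,k)\|+(1+t)^{1/2}\sup_k\Theta(t,k)&\le Ce^{-2\sigma t},\\
\Big(L^{-3}\sum_{k\ne0}\jb k^{-4}\|S_0(t,k)\|^2\Big)^{1/2}&\le C(1+t)^{-3/4}e^{-2\sigma t},\\
\Big(L^{-3}\sum_{k\ne0}\jb k^{-4}\Theta(t,k)^2\Big)^{1/2}&\le C(1+t)^{-5/4}e^{-2\sigma t}.
\end{aligned}
\end{equation}
Using $b(s)\le(1+s)^{-3/4}+L^{-3/2}$ and $\sigma^{-1/2}\le CL$, we also have
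\begin{equation}\label{conv}
\int_0^t\frac{e^{-\sigma(t-s)}\,b(s)}{(1+t-s)^{1/2}}\,ds\le C,\qquad \int_0^t\frac{b(s)}{(1+t-s)^{5/4}}\,ds\le Cb(t).
\end{equation}

For $\chi\in C_c^\infty(\R^3\times\R^3)$, define a local average and a seminorm by
\begin{gather*}
\jb{g,\chi}_x=\iint g(x+y,v)\chi(y,v)\,dydv,\\
[g]=L^{-3/2}\sum_{k\ne0}\jb k^{-2}\int|\hat g(k,v)|\,dv.
\end{gather*}
Expanding $g$ in a Fourier series, we see that
\begin{equation}\label{avg}
|\jb{g-\bar g,\chi}_x|\le C_\chi[g].
\end{equation}

\begin{lemma}\label{lemlin}
Let $Dg+\LL g=h$ on $[0,T]$, with $\|g(t)\|_2$ bounded and $\bP h=0$. Let $p\in\{1,2\}$ and $\lambda\in\{0,\sigma\}$, and assume that
\[
\|g(0)\|_2\le B,\qquad \|h(t)/\nu\|_2\le Be^{-\lambda t}b(t)^p.
\]
Then there is $\gamma(t,k)\ge0$ with $\|\gamma(t)\|_{\ell^2}\le CBe^{-\lambda t}b(t)^p$ such that, for all $k$,
\begin{equation}\label{mode}
\int\jb v^2\big|\hat g(t,k)-S_0(t,k)\hat g(0,k)\big|\,dv\le C\Gamma(t,k),
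\end{equation}
where
\[
\Gamma(t,k)=\gamma(t,k)+\Theta(t,k)\gamma(0,k)+\int_0^t\Theta(t-s,k)\gamma(s,k)\,ds.
\]
If in addition $\lambda=0$ or $\bP\bar g(0)=0$, then
\begin{equation}\label{lin}
\|g(t)\|_2+b(t)^{-1}[g(t)]\le CBe^{-\lambda t}.
\end{equation}
The constants do not depend on $T$.
\end{lemma}

\noindent{\bf Proof.} Since $g$ need not take values in $H$, we use a splitting of the type found in \cite{Caf,GMM,DLL}. Let $K_N=\mathbf 1_{|v|\le N}K$. By \eqref{K} we can fix $N$ so that $\|\nu^{-1}(K-K_N)g\|_2\le\frac14\|g\|_2$. By \eqref{J}, the equation
\[
g_1=g^0+\J\big((K-K_N)g_1+h\big)
\]
is solved by contraction in the norm $\sup_{s\le t}e^{\nu_0s/2}\|g_1(s)\|_2$, for every $t\le T$. This gives
\[
\|g_1(t)\|_2\le Ce^{-\frac{\nu_0}2t}B+C\sup_{s\le t}e^{-\frac{\nu_0}2(t-s)}\|h(s)/\nu\|_2\le CBe^{-\lambda t}b(t)^p.
\]
Define
\[
\gamma(t,k)=\int\jb v^3|\hat g_1(t,k,v)|\,dv+\|K_N\hat g_1(t,k)\|_H.
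\]
By Minkowski's inequality, Parseval's identity and \eqref{K}, $\|\gamma(t)\|_{\ell^2}\le C\|g_1(t)\|_2$.

The rest $g_2=g-g_1$ satisfies
\begin{equation}\label{g2}
g_2=\J(Kg_2+K_Ng_1).
\end{equation}
It is therefore given by $\hat g_2(t,k)=\int_0^tS(t-s,k)K_N\hat g_1(s,k)ds$. Indeed, this formula defines a solution of \eqref{g2} in $L^2(\Omega;H)$. That solution is bounded in $\|\cdot\|_2$ by \eqref{grad}, and such solutions are unique by Gronwall's inequality. We claim that
\begin{equation}\label{claim}
\|\hat g_2(t,k)-S_0(t,k)\hat g(0,k)\|_H\le C\Gamma(t,k).
\end{equation}
For $|k|>1$ this follows from \eqref{S0}. Let $|k|\le1$. By \eqref{SS0}, we may replace $S$ by $S_0$ in the formula for $\hat g_2$. Applying $\bP$ to $Dg_1+\LL g_1+K_Ng_1=h$ gives
\[
\bP K_N\hat g_1=-\partial_t\bP\hat g_1-\bP(ik\cdot v\,\hat g_1).
\]
Since $S_0=S_0\bP$, an integration by parts yields
\begin{multline*}
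\int_0^tS_0(t-s)K_N\hat g_1(s)\,ds=S_0(t)\hat g(0)-\bP\hat g_1(t)\\
-\int_0^t\Big\{(\partial_tS_0)(t-s)\bP\hat g_1(s)+S_0(t-s)\bP\big(ik\cdot v\,\hat g_1(s)\big)\Big\}ds.
\end{multline*}
Now \eqref{S0} proves \eqref{claim}. Adding $\hat g_1$ gives \eqref{mode}.

Assume that $\lambda=0$ or $\bP\bar g(0)=0$. The first bounds in \eqref{ker} and \eqref{conv} give $\|\Gamma(t)\|_{\ell^2}\le CBe^{-\lambda t}$. So \eqref{claim} gives $\|g_2(t)\|_{L^2(\Omega;H)}\le CBe^{-\lambda t}$. By \eqref{g2}, \eqref{grad} and \eqref{J}, the same bound holds for $\|g_2(t)\|_2$, and hence for $\|g(t)\|_2$. Finally, \eqref{mode}, \eqref{ker} and the Cauchy--Schwarz inequality give
\[
[g(t)]\le CBe^{-\lambda t}\Big\{b(t)+\int_0^t(1+t-s)^{-5/4}b(s)\,ds\Big\}.
\]
Together with \eqref{conv}, this proves \eqref{lin}. $\hfill\Box$

\begin{lemma}\label{lemstab}
There is $\delta_1>0$ with the following property. Let $F,F'$ be solutions on $[0,T]$ such that $\|F(t)-\mu\|_\infty$ and $\|F'(t)-\mu\|_\infty$ are at most $\delta_1b(t)$. Then $g=F-F'$ satisfies
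\[
\|g(t)\|_2+b(t)^{-1}[g(t)]\le Ce^{-\lambda t}\|g(0)\|_2
\]
with $\lambda=0$. If $\bP\bar g(0)=0$, the same holds with $\lambda=\sigma$.
\end{lemma}

\noindent{\bf Proof.} Let $Y=\sup_{t\le T}e^{\lambda t}\|g(t)\|_2$, which is finite. The source $h=Q(f,f)-Q(f',f')$ satisfies $\bP h=0$. By \eqref{diff}, Lemma \ref{lemlin} applies with $B=\|g(0)\|_2+C\delta_1Y$ and gives $Y\le CB$. For small $\delta_1$ we conclude that $B\le2\|g(0)\|_2$, and \eqref{lin} finishes the proof. $\hfill\Box$

\subsection{Weighted $L^\infty$ Estimate from Local Averages}

Let $\Omega_\#\subset\Omega$ be the cubic grid with spacing $L/\lceil L\rceil$. It has at most $8L^3$ points. With $C_K$ from \eqref{K}, fix $T_1\ge1$ so large that
\[
(1+C_KT_1)e^{-\nu_0T_1}\le\frac\vartheta2,\qquad\text{where }\ \vartheta:=\frac12(1+T_1)^{-3/4}e^{-\nu_0T_1/4}.
\]
This choice of $\vartheta$ ensures that
\begin{equation}\label{theta}
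\vartheta\, b(t)\le\tfrac12b(t+T_1),\qquad \vartheta e^{\sigma T_1}\le\tfrac12.
\end{equation}
The next lemma rests on the double Duhamel iteration of Vidav \cite{Vid} and Guo \cite{Guo1}. We need a form in which the lower order term consists of finitely many linear functionals at each grid point.

\begin{lemma}\label{lempt}
There are $\delta_2,C>0$ and a finite set $\mathcal X\subset C_c^\infty(\R^3\times\R^3)$, independent of $L$, with the following property. Suppose that $\|F(0)-\mu\|_\infty\le\delta_2$ and $\|F'(0)-\mu\|_\infty\le\delta_2$. Then both solutions exist on $[0,T_1]$, and $g=F-F'$ satisfies
\begin{gather}
\sup_{t\le T_1}\|g(t)\|_\infty\le C\|g(0)\|_\infty,\label{pt1}\\
\|g(T_1)\|_\infty\le\vartheta\|g(0)\|_\infty+\max_{\chi\in\mathcal X,\ x\in\Omega_\#}|\jb{g(0),\chi}_x|.\label{pt2}
\end{gather}
\end{lemma}

\noindent{\bf Proof.} From $Df+R[F]f=Kf+Q_+(f,f)$ and $R[F]\ge0$ we get
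\[
\|f(t)\|_\infty\le\|f(0)\|_\infty+C\int_0^t\big(\|f(s)\|_\infty+\|f(s)\|_\infty^2\big)ds.
\]
So for small $\delta_2$, both solutions exist on $[0,T_1]$ and stay within $C\delta_2$ of $\mu$. By \eqref{diff} and \eqref{J},
\begin{equation}\label{duh}
g=g^0+\J Kg+\J h,\qquad \sup_{t\le T_1}\|\J h(t)\|_\infty\le C\delta_2\sup_{t\le T_1}\|g(t)\|_\infty.
\end{equation}
Gronwall's inequality gives \eqref{pt1} if $\delta_2$ is small.

Let $\{\chi_i\}\subset C_c^\infty$ be a dense sequence in $L^1(\R^6)$. Suppose that, for every large $n$, \eqref{pt2} fails with $\delta_2=1/n$ and $\mathcal X=\{n\chi_1,\dots,n\chi_n\}$, on some torus of side $L_n\geq1$. Let $g_n$ be the corresponding difference, divided by its initial norm, so that $\|g_n(0)\|_\infty=1$. Then
\[
C\ge\|g_n(T_1)\|_\infty>\vartheta+n\max_{i\le n,\ x\in\Omega_\#}|\jb{g_n(0),\chi_i}_x|.
\]
Choose $(x_n,v_n)$ with $w(v_n)|g_n(T_1,x_n,v_n)|>\vartheta$. After a translation by a grid point, $|x_n|\le1$. The last display shows that $g_n(0)$ is weakly null on $\R^3\times\R^3$.

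By \eqref{duh},
\[
g_n=\sum_{m\ge0}(\J K)^mg_n^0+o(1)
\]
in $\|\cdot\|_\infty$, uniformly on $[0,T_1]$, and the $m$-th term is bounded by $(C_KT_1)^m/m!$. By \eqref{carl} below and \eqref{K}, the operator $K$ has a kernel $\mathsf k(v,u)$ with $\sup_v\int|\mathsf k(v,u)|w(u)^{-1}du<\infty$. Both $K$ and the damped free flow therefore preserve weakly null sequences. By dominated convergence in the time integrals, $g_n(\tau)$ is weakly null for every $\tau\in[0,T_1]$.

Iterating \eqref{duh} once gives $g_n=g_n^0+\J Kg_n^0+(\J K)^2g_n+o(1)$. At time $T_1$, the first two terms have total norm at most $(1+C_KT_1)e^{-\nu_0T_1}\le\vartheta/2$. We reach a contradiction if we show that, along a subsequence,
\begin{equation}\label{zero}
w(v_n)\big((\J K)^2g_n\big)(T_1,x_n,v_n)\to0.
\end{equation}
If $v_n$ is unbounded, this follows from the factor $\jb v$ in \eqref{K}. Let $v_n$ be bounded. Fix $s\in(0,T_1)$, and put $y_n=x_n-(T_1-s)v_n$ and $p_{n,s}(v)=(\J Kg_n)(s,y_n,v)$. For $\psi\in C_c^\infty(\R^3)$,
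\[
\int p_{n,s}\psi\,dv=\int_0^s\!\!\iint e^{-\nu(v)(s-\tau)}\psi(v)\mathsf k(v,u)\,g_n(\tau,y_n-(s-\tau)v,u)\,dudv\,d\tau.
\]
For $\tau<s$, the inner integral pairs $wg_n(\tau)$ with the translate by $y_n$ of a fixed function in $L^1(\R^6)$. As $y_n$ is bounded, these translates are relatively compact in $L^1$, so the inner integral tends to $0$. Thus $p_{n,s}$ is weakly null, and $\N(p_{n,s})\to0$ by Lemma \ref{lemQ}(ii). The absolute value of the left side of \eqref{zero} is at most $C\int_0^{T_1}\N(p_{n,s})ds$. This tends to $0$ by dominated convergence. $\hfill\Box$

\subsection{Global Existence and Decay}\label{secmain}

We can now combine the three preceding subsections.

\medskip

\noindent{\bf Proof of Theorem \ref{thm1}:} Let $\delta>0$ be a small constant. It is fixed in Steps 1 and 2, where all constants $C$ in the deterministic estimates are independent of $\delta$. Take $T_0$ from Lemma \ref{lemlayer} with $\delta_0=\delta^2$. Let $\A_0$ be the event that \eqref{layer} holds and
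\begin{equation}\label{mean0}
|\bar U(0)|\le\delta^2L^{-3/2}.
\end{equation}
The vector $\bar U(0)$ is centered by \eqref{norm}, and it is a Lipschitz function of $\xi\in L^2(\Omega)$ with constant $CL^{-3/2}$. So Lemmas \ref{lemC} and \ref{lemlayer} give
\begin{equation}\label{P0}
\Prob(\A_0^c)\le C_\delta L^3e^{-c_\delta\e^{-3}}.
\end{equation}
On $\A_0$ we have $\|\mu_\xi-\mu\|_\infty\le C\delta^2L^{-3/2}$.

For the rest of this proof we write $f(t)=F(T_0+t)-\mu$ and $t_j=jT_1$. Define
\[
\A_{j+1}=\A_j\cap\big\{\|f(t_{j+1})\|_\infty\le\delta b(t_{j+1})\big\},\qquad \A=\bigcap_{j\ge0}\A_j.
\]
Assume $\delta\le\delta_2$. By Lemma \ref{lempt} with $F'=\mu$, on $\A_j$ the function $f$ exists up to time $t_{j+1}$, and
\begin{equation}\label{boot}
\|f(t)\|_\infty\le C\delta b(t),\qquad 0\le t\le t_{j+1}.
\end{equation}
We require $C\delta\le\delta_1$, and also $\|\mu_\xi-\mu\|_\infty\le\min\{\delta_1,\delta_2\}L^{-3/2}$. The sets $\A_j$ are translation invariant. They are closed in $C(\Omega;\R^n)$, by \eqref{lip0} with $q=\infty$ and by \eqref{pt1}.

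\medskip

\noindent{\it Step 1. The spatial mean.} On $\A_j$, apply Lemma \ref{lemlin} to $g=f$ and $h=Q(f,f)$, with $p=2$, $\lambda=0$ and $B=C\delta^2L^{3/2}$. Since $\Theta(t,0)=e^{-c_*t}$, the case $k=0$ of \eqref{mode} gives
\[
\int|\bar f(t)-\bP\bar f(0)|\,dv\le C\delta^2b(t)^2.
\]
By the conservation laws, $\bP\bar f(0)=\mu\,\mathbf e\cdot\bar U(0)$. So by \eqref{mean0}, for small $\delta$ and all $\chi\in\mathcal X$,
\[
|\jb{\bar f(t_j),\chi}_x|\le C\delta^2b(t_j)\le\tfrac\delta4b(t_{j+1}).
\]
Put $Z_{j,\chi,x}=\jb{f(t_j)-\bar f(t_j),\chi}_x$. By \eqref{pt2} and \eqref{theta}, a field $\xi\in\A_j$ belongs to $\A_{j+1}$ provided that
\begin{equation}\label{Z}
|Z_{j,\chi,x}|\le\tfrac\delta4b(t_{j+1})\qquad\text{for all }\chi\in\mathcal X,\ x\in\Omega_\#.
\end{equation}

\medskip

\noindent{\it Step 2. Late times.} Let $g(t)=F(T_0+t)-\mu_\xi$. Then $\bP\bar g(0)=0$, $\|g(0)\|_2\le C\delta^2L^{3/2}$ and $[g]=[f]$. Apply Lemma \ref{lemstab} with the stationary solution $F'=\mu_\xi$. With \eqref{avg}, it gives on $\A_j$
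\[
|Z_{j,\chi,x}|\le C\delta^2L^{3/2}e^{-\sigma t_j}b(t_j).
\]
For $j\ge j_*:=\lceil2L^3/c_1\rceil$ we have $L^{3/2}e^{-\sigma t_j}\le1$, so \eqref{Z} holds if $\delta$ is small. We now fix $\delta$. Then $\A=\A_{j_*}$.

\medskip

\noindent{\it Step 3. Concentration.} From here on, constants may depend on $\delta$. Let $\xi,\xi'\in\A_j$. By \eqref{avg}, Lemma \ref{lemstab} and \eqref{lip0},
\[
|Z_{j,\chi,x}(\xi)-Z_{j,\chi,x}(\xi')|\le Cb(t_j)\|\xi-\xi'\|_{L^2(\Omega)}.
\]
The equation, the law of $\xi$ and the set $\A_j$ are translation invariant. So $\E[\mathbf 1_{\A_j}Z_{j,\chi,x}]$ does not depend on $x\in\Omega$. Since $\int_\Omega Z_{j,\chi,x}dx=0$, this expectation vanishes.

Suppose that $\Prob(\A_j)\ge1/2$. We apply Lemma \ref{lemC} to each of the conditions \eqref{Z} and use $b(t_j)\le Cb(t_{j+1})$. This gives
\[
\Prob(\A_j\setminus\A_{j+1})\le CL^3e^{-c\e^{-3}},
\]
with constants independent of $j$. We may use the same constants in \eqref{P0}. Take $c_0\le c/8$. Under \eqref{range}, with $\e_0$ small,
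\[
(j_*+1)CL^3e^{-c\e^{-3}}\le e^{-c_0\e^{-3}}\le\tfrac12.
\]
By induction, $\Prob(\A_j)\ge1-e^{-c_0\e^{-3}}$ for all $j\le j_*$. Hence $\A$ has the stated probability. On $\A$ the solution is global and satisfies \eqref{boot} for all $t$. It is unique by Proposition \ref{proploc}.

\medskip

\noindent{\it Step 4. The rate.} On $\A$, the function $g$ of Step 2 satisfies $\|g(t)\|_\infty\le Cb(t)$. In particular $\|g(L^2)\|_2\le C$. Since $b$ is nonincreasing, Lemma \ref{lemstab} applies with $L^2$ as the initial time. For $t\ge2L^2$ and $\chi\in\mathcal X$ it gives
\[
|\jb{g(t),\chi}_x|\le C[g(t)]+CL^{-3/2}\|g(t)\|_2\le CL^{-3/2}e^{-\sigma t}.
\]
By \eqref{pt2} with $F'=\mu_\xi$,
\[
\|g(t_{j+1})\|_\infty\le\vartheta\|g(t_j)\|_\infty+CL^{-3/2}e^{-\sigma t_j}\qquad\text{for }t_j\ge2L^2.
\]
We iterate this inequality, using \eqref{theta} and \eqref{pt1}. As $\sigma t\le C$ for $t\le2L^2+T_1$, we obtain for all $t\ge0$
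\[
\|g(t)\|_\infty\le Cb(t)e^{-\sigma t}\le C(1+t)^{-3/4}e^{-\sigma t/2}.
\]
With \eqref{layer} and $c_0\le c_1/2$, this proves \eqref{decay}. $\hfill\Box$

\section{Sharp Asymptotics and the Size of the Torus}

\subsection{The Final Period of Decay}

We return to the original time variable and write $f=F-\mu$. By \eqref{boot} and Lemmas \ref{lemlayer} and \ref{lemstab}, for all $\xi,\xi'\in\A$ and $t\ge0$,
\begin{equation}\label{two}
\|f(t)\|_\infty\le Cb(t),\qquad \|f(t)-f'(t)\|_2\le C\|\xi-\xi'\|_{L^2(\Omega)}.
\end{equation}
The next lemma shows that the hydrodynamic fields follow the linear evolution of their initial values.

\begin{lemma}\label{lemY}
Let $Y(t,k)=\hat U(t,k)-S_0(t,k)\hat U(0,k)$. For $1\le t\le L^2$,
\[
\E\Big[\mathbf 1_\A\,L^{-3}\sum_{k\ne0}|Y(t,k)|^2\Big]\le C\big(t^{-2}+\e^3t^{-7/4}\big).
\]
\end{lemma}

\noindent{\bf Proof.} For $s\le t$ we have $b(s)\le C(1+s)^{-3/4}$. We split the frequencies at $k_t=t^{-5/12}$.

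\medskip

\noindent{\it Case 1. $|k|\ge k_t$.} Apply Lemma \ref{lemlin} to $g=f$ with $p=2$, $\lambda=0$ and $B=CL^{3/2}$. Since $k_t^2t=t^{1/6}$, we have $\Theta(\tau,k)\le C/t$ for $\tau\ge t/2$ and $|k|\ge k_t$. So on $\A$, by \eqref{mode} and \eqref{ker},
\begin{align*}
\Big(L^{-3}\sum_{|k|\ge k_t}|Y(t,k)|^2\Big)^{1/2}&\le\frac Ct+\frac Ct\int_0^{t/2}\frac{ds}{(1+s)^{3/2}}+\frac C{t^{3/2}}\int_{t/2}^t\frac{ds}{(1+t-s)^{1/2}}\\
&\le\frac Ct.
\end{align*}

\noindent{\it Case 2. $0<|k|<k_t$.} Let $\xi,\xi'\in\A$. By \eqref{two} and \eqref{diff}, Lemma \ref{lemlin} applies to $g=f-f'$ with $p=1$, $\lambda=0$ and $B=C\|\xi-\xi'\|_{L^2}$. Bounding $\gamma(s,k)$ by $\|\gamma(s)\|_{\ell^2}$, we get
\[
|Y(t,k)-Y'(t,k)|\le CB\Big(t^{-1/2}+\int_0^t\frac{ds}{(1+t-s)^{1/2}(1+s)^{3/4}}\Big)\le CBt^{-1/4}.
\]
Translating $\xi$ by $y$ multiplies $Y(t,k)$ by $e^{ik\cdot y}$. As $k\ne0$, it follows that $\E[\mathbf 1_\A Y(t,k)]=0$. Lemma \ref{lemC}, applied to each real component, gives $\E[\mathbf 1_\A|Y(t,k)|^2]\le C\e^3t^{-1/2}$. There are at most $CL^3k_t^3$ such frequencies, so their contribution is at most $C\e^3t^{-7/4}$. $\hfill\Box$

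\medskip

\noindent{\bf Proof of Theorem \ref{thm2}:} Let
\[
\mathcal E_j^0(t)=L^{-3}\sum_{k\ne0}e^{-2\kappa_jt|k|^2}\big|\Pi_j(k/|k|)\hat U(0,k)\big|^2
\]
be the energy of the $j$-th mode of the linear evolution. The field $U(0,\cdot)$ is centered and stationary, and its values at distance at least $\e$ are independent. Hence
\[
\E\big[\hat U(0,k)\hat U(0,k)^*\big]=\e^3\int_{|y|\le1}\mathcal C(y)e^{-i\e k\cdot y}dy=\e^3\big(\Sigma+O(\e|k|)\big).
\]
In the variable $z=\sqrt t\,k$, the lattice has mesh $2\pi\sqrt t/L\le2\pi\sqrt\e$. Convergence of Riemann sums gives, uniformly in the stated range,
\begin{equation}\label{lead}
\begin{aligned}
\e^{-3}t^{3/2}\,\E\mathcal E_j^0(t)&=\frac1{(2\pi)^3}\int_{\R^3}e^{-2\kappa_j|z|^2}\operatorname{tr}\big(\Pi_j(z/|z|)\Sigma\big)dz+o(1)\\
&=(8\pi\kappa_j)^{-3/2}I_j+o(1).
\end{aligned}
\end{equation}
Each $\hat U(0,k)$ is centered, and is a Lipschitz function of $\xi\in L^2(\Omega)$ with constant $C$. By Lemma \ref{lemC}, $\E|\hat U(0,k)|^4\le C\e^6$. The Cauchy--Schwarz inequality then gives
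\[
\E[\mathbf 1_{\A^c}\mathcal E_j^0(t)]\le C\e^3t^{-3/2}\,\Prob(\A^c)^{1/2}.
\]
So \eqref{lead} also holds for $\E[\mathbf 1_\A\mathcal E_j^0(t)]$. Finally, the triangle inequality, Lemma \ref{lemY} and $t\ge\e^{-7}$ give
\[
\Big|\E[\mathbf 1_\A\mathcal E_j(t)]^{1/2}-\E[\mathbf 1_\A\mathcal E_j^0(t)]^{1/2}\Big|^2\le C\big(t^{-2}+\e^3t^{-7/4}\big)\le C\e^{1/2}\cdot\e^3t^{-3/2}.
\]
Since $\Prob(\A)\to1$, we obtain \eqref{saffman}. $\hfill\Box$

\subsection{Larger Tori}

A uniform rate forces the initial moments to have almost the same average over all large cubes. In a sufficiently large torus, some cube violates this condition.

\medskip

\noindent{\bf Proof of Theorem \ref{thm3}:} Let $\phi(v)$ be a component of $\mathbf e(v)$ for which $u(\zeta)=\int\phi(v)\Psi(\zeta,v)dv$ is not constant. The function $u$ is bounded and Lipschitz. Its Gaussian average $\tilde u(z)=\E u(\xi(0)+z)$ is not constant either. Otherwise the Fourier transform of $u$ would be supported at the origin, and $u$ would be a bounded polynomial. Fix $z_*$ with $d:=|\tilde u(z_*)-\tilde u(0)|>0$.

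For a cube $\mathsf Q\subset\Omega$ of side $\ell$, put $u_{\mathsf Q}=\ell^{-3}\int_{\mathsf Q}u(\xi(x))dx$. Suppose that \eqref{rate} holds. Integrating the conservation law
\[
\partial_t\int\phi(F-M)\,dv+\nabla_x\cdot\int v\phi(F-M)\,dv=0
\]
over $[0,t]\times\mathsf Q$, we find
\[
\Big|u_{\mathsf Q}-\int\phi M\,dv\Big|\le C\varpi(t)+\frac{Ct}\ell\sup\varpi.
\]
Choose first $t$ and then $\ell\ge1$ so that the right side is at most $d/4$. These choices do not depend on $\e$, $L$ or $M$. Thus \eqref{rate} implies
\begin{equation}\label{cubes}
|u_{\mathsf Q_1}-u_{\mathsf Q_2}|\le d/2\qquad\text{for all cubes }\mathsf Q_1,\mathsf Q_2\text{ of side }\ell.
\end{equation}

Let $\mathsf Q^+$ be the cube of side $\ell+1$ concentric with $\mathsf Q$. For $z\in\{0,z_*\}$, the event
\[
\mathcal B_{\mathsf Q,z}=\{|u_{\mathsf Q}-\tilde u(z)|\le d/8\}
\]
depends only on the restriction of $W$ to $\mathsf Q^+$. Shift $W$ by $h=z(\e^{3/2}\int\varphi)^{-1}\mathbf 1_{\mathsf Q^+}$. This replaces $\xi$ by $\xi+z$ on $\mathsf Q$, and $\|h\|_{L^2}^2\le C_2\e^{-3}$. After the shift, $u_{\mathsf Q}$ has mean $\tilde u(z)$, and its variance is at most $C\e^3$ by Lemma \ref{lemC}. So for small $\e$, the shifted probability of $\mathcal B_{\mathsf Q,z}$ is at least $1/2$. The Cameron--Martin density \cite{Bog} has second moment $\exp(\|h\|_{L^2}^2)$. By the Cauchy--Schwarz inequality,
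\[
\Prob(\mathcal B_{\mathsf Q,z})\ge\tfrac14\exp(-C_2\e^{-3}).
\]
The torus contains $N_L=\lfloor L/(\ell+1)\rfloor^3$ disjoint cubes $\mathsf Q^+$, and the restrictions of $W$ to them are independent. With probability at least
\[
1-2\exp\big(-\tfrac14N_Le^{-C_2\e^{-3}}\big),
\]
some $\mathcal B_{\mathsf Q_1,0}$ and some $\mathcal B_{\mathsf Q_2,z_*}$ both occur. In that case $|u_{\mathsf Q_1}-u_{\mathsf Q_2}|\ge3d/4$, which contradicts \eqref{cubes}. If $L\ge\exp(C_1\e^{-3})$ with $C_1$ large, this probability is at least $1-\exp(-\e^{-3})$. $\hfill\Box$

\section{Appendix}

\subsection{Estimates on the Collision Operator}

Write $u-v=z+y$, with $z$ parallel and $y$ orthogonal to $\omega$. Then $v'=v+z$ and $u'=v+y$, and we obtain Carleman's representation \cite{Gla}
\begin{equation}\label{carl}
Q_+(f,g)(v)=2\int_{\R^3}\frac{g(v+z)}{|z|}\int_{z^\perp}f(v+y)\,dy\,dz.
\end{equation}

\noindent{\bf Proof of Lemma \ref{lemQ}:} (i) Conservation of energy gives
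\[
\frac{w(v)}{w(u')w(v')}\le Ce^{-a|u|^2}\big(\jb{v'}^{-4}+\jb{u'}^{-4}\big).
\]
The hard sphere kernel is symmetric under the exchange of $u'$ and $v'$, so the two terms contribute equally. In the variables of \eqref{carl},
\begin{align*}
wQ_+(w^{-1},w^{-1})&\le C\int_{\R^3}\frac{\jb{v+z}^{-4}}{|z|}\int_{z^\perp}e^{-a|v+z+y|^2}dy\,dz\\
&\le C\int_{\R^3}\frac{\jb{v+z}^{-4}}{|z|}\,dz\le C\jb v^{-1}.
\end{align*}
The bounds \eqref{bil} now follow from Minkowski's inequality.

(ii) The functions $u\mapsto\jb v^{-1}|v-u|$ are uniformly Lipschitz and bounded by $2\jb u$. After division by $w(u)$ they form a relatively compact set in $L^1$. Hence $\sup_v\jb v^{-1}|R[g_n](v)|\to0$.

For the gain term, by (i) it is enough to consider a bounded sequence of velocities $v_n$. Put
\[
\beta_n(\theta)=\int_0^\infty g_n(v_n+r\theta)\,r\,dr,\qquad\theta\in\Sp.
\]
Let $\mathcal F\beta(\omega)$ be the integral of $\beta$ over the great circle orthogonal to $\omega$. Using polar coordinates for $z$ and $y$ in \eqref{carl}, we get
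\[
\sup_{|h|\le1/w}w(v_n)|Q_+(g_n,h)(v_n)|\le C\|\mathcal F\beta_n\|_{L^1(\Sp)}.
\]
The sequence $\beta_n$ is bounded. For $\psi\in C(\Sp)$,
\[
\int_{\Sp}\beta_n\psi\,d\theta=\int_{\R^3}g_n(u)\,\psi\Big(\frac{u-v_n}{|u-v_n|}\Big)\frac{du}{|u-v_n|}\to0,
\]
because the functions multiplying $wg_n$ are relatively compact in $L^1$. So $\beta_n\rightharpoonup0$ in $L^2(\Sp)$. By the Funk--Hecke formula, $\mathcal F$ acts on spherical harmonics of degree $l$ as multiplication by $2\pi P_l(0)$, where $P_l$ is the Legendre polynomial. Since $P_l(0)\to0$, the operator $\mathcal F$ is compact on $L^2(\Sp)$. Therefore $\mathcal F\beta_n\to0$ strongly.

(iii) Let $\{\psi_i\}\subset C_c^\infty$ be dense in $L^1(\R^3)$. If the assertion fails for each set $\{n\psi_1,\dots,n\psi_n\}$, there are functions $g_n$ with $|g_n|\le1/w$ and
\[
C\ge\N(g_n)>\eta+n\max_{i\le n}\Big|\int g_n\psi_i\,dv\Big|.
\]
Then $g_n$ is weakly null, and this contradicts (ii). $\hfill\Box$

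\subsection{Concentration on a Subset}

We use the classical Gaussian inequalities \cite{Bog,Led}. A functional of $W$ which is $s$-Lipschitz under shifts by $L^2$ functions has variance at most $s^2$. It deviates from its mean by more than $z$ with probability at most $2e^{-z^2/(2s^2)}$.

\medskip

\noindent{\bf Proof of Lemma \ref{lemC}:} Extend $Z$ by
\[
\tilde Z(\xi)=\inf_{\xi'\in\mathcal B}\big\{Z(\xi')+\Lambda\|\xi-\xi'\|_{L^2}\big\}.
\]
This function is $\Lambda$-Lipschitz on $L^2(\Omega;\R^n)$ and equals $Z$ on $\mathcal B$. Since $\|\varphi\|_{L^1}\le1$, shifting $W$ by $h$ changes $\xi$ by at most $\e^{3/2}\|h\|_{L^2}$ in $L^2$. So the Gaussian inequalities apply to $\tilde Z$ with $s=\Lambda\e^{3/2}$.

Let $\bar z=\E\tilde Z$. Since $\E[\mathbf 1_{\mathcal B}Z]=0$,
\[
\E[\mathbf 1_{\mathcal B}Z^2]+\bar z^2\,\Prob(\mathcal B)=\E\big[\mathbf 1_{\mathcal B}(\tilde Z-\bar z)^2\big]\le s^2.
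\]
This proves the first bound and shows that $|\bar z|\le2s$. If $z\ge4s$, then $|Z|>z$ implies $|\tilde Z-\bar z|>z/2$, which has probability at most $2e^{-z^2/(8s^2)}$. If $z<4s$, the second bound is trivial because $8e^{-2}>1$. $\hfill\Box$

\begin{thebibliography}{99}

\bibitem{AMUXY} R. Alexandre, Y. Morimoto, S. Ukai, C.-J. Xu, T. Yang, \emph{Bounded solutions of the Boltzmann equation in the whole space}, Kinet. Relat. Models \textbf{4} (2011), 17--40.

\bibitem{Ark} L. Arkeryd, \emph{Stability in $L^1$ for the spatially homogeneous Boltzmann equation}, Arch. Rational Mech. Anal. \textbf{103} (1988), 151--167.

\bibitem{AEP} L. Arkeryd, R. Esposito, M. Pulvirenti, \emph{The Boltzmann equation for weakly inhomogeneous data}, Comm. Math. Phys. \textbf{111} (1987), 393--407.

\bibitem{BT} G. K. Batchelor, A. A. Townsend, \emph{Decay of turbulence in the final period}, Proc. Roy. Soc. London A \textbf{194} (1948), 527--543.

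\bibitem{Bog} V. I. Bogachev, \emph{Gaussian Measures}, American Mathematical Society, Providence, 1998.

\bibitem{BuTz} N. Burq, N. Tzvetkov, \emph{Random data Cauchy theory for supercritical wave equations I: local theory}, Invent. Math. \textbf{173} (2008), 449--475.

\bibitem{Caf} R. E. Caflisch, \emph{The fluid dynamic limit of the nonlinear Boltzmann equation}, Comm. Pure Appl. Math. \textbf{33} (1980), 651--666.

\bibitem{Cao} C. Cao, \emph{Cutoff Boltzmann equation with polynomial perturbation near Maxwellian}, arXiv:2207.10272.

\bibitem{CD} B. Castillo, A. Dunlap, \emph{McKean--Vlasov limits of scaling-critical reaction-diffusion equations with random initial data}, arXiv:2509.06260.

\bibitem{Cor} S. Corrsin, \emph{The decay of isotropic temperature fluctuations in an isotropic turbulence}, J. Aeronaut. Sci. \textbf{18} (1951), 417--423.

\bibitem{DV} L. Desvillettes, C. Villani, \emph{On the trend to global equilibrium for spatially inhomogeneous kinetic systems: the Boltzmann equation}, Invent. Math. \textbf{159} (2005), 245--316.

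\bibitem{DL} R. J. DiPerna, P.-L. Lions, \emph{On the Cauchy problem for Boltzmann equations: global existence and weak stability}, Ann. of Math. \textbf{130} (1989), 321--366.

\bibitem{DHWY} R. Duan, F. Huang, Y. Wang, T. Yang, \emph{Global well-posedness of the Boltzmann equation with large amplitude initial data}, Arch. Ration. Mech. Anal. \textbf{225} (2017), 375--424; arXiv:1603.06037.

\bibitem{DLL} R. Duan, Z. Li, S. Liu, \emph{Polynomial tail solutions for Boltzmann equation in the whole space}, preprint, 2022.

\bibitem{DW} R. Duan, Y. Wang, \emph{The Boltzmann equation with large-amplitude initial data in bounded domains}, Adv. Math. \textbf{343} (2019), 36--109.

\bibitem{EP} R. S. Ellis, M. A. Pinsky, \emph{The first and second fluid approximations to the linearized Boltzmann equation}, J. Math. Pures Appl. \textbf{54} (1975), 125--156.

\bibitem{GT} I. Gallagher, I. Tristani, \emph{On the convergence of smooth solutions from Boltzmann to Navier--Stokes}, Ann. H. Lebesgue \textbf{3} (2020), 561--614.

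\bibitem{GPV} I. M. Gamba, V. Panferov, C. Villani, \emph{Upper Maxwellian bounds for the spatially homogeneous Boltzmann equation}, Arch. Ration. Mech. Anal. \textbf{194} (2009), 253--282.

\bibitem{Gla} R. T. Glassey, \emph{The Cauchy Problem in Kinetic Theory}, SIAM, Philadelphia, 1996.

\bibitem{GNO} A. Gloria, S. Neukamm, F. Otto, \emph{Quantification of ergodicity in stochastic homogenization: optimal bounds via spectral gap on Glauber dynamics}, Invent. Math. \textbf{199} (2015), 455--515.

\bibitem{GMM} M. P. Gualdani, S. Mischler, C. Mouhot, \emph{Factorization of non-symmetric operators and exponential $H$-theorem}, M\'em. Soc. Math. Fr. \textbf{153} (2017).

\bibitem{Guo1} Y. Guo, \emph{Decay and continuity of the Boltzmann equation in bounded domains}, Arch. Ration. Mech. Anal. \textbf{197} (2010), 713--809.

\bibitem{Guo2} Y. Guo, \emph{Bounded solutions for the Boltzmann equation}, Quart. Appl. Math. \textbf{68} (2010), 143--148.

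\bibitem{GL} Y. Guo, S. Liu, \emph{The Boltzmann equation with weakly inhomogeneous data in bounded domain}, arXiv:1604.05760.

\bibitem{HJKLP} L. He, J.-C. Jiang, J.-I. Kim, D. Lee, S. Park, \emph{A kinetic concentration criterion for large-data Boltzmann dynamics}, arXiv:2610.12093.

\bibitem{HZ} D. Hoff, K. Zumbrun, \emph{Multi-dimensional diffusion waves for the Navier--Stokes equations of compressible flow}, Indiana Univ. Math. J. \textbf{44} (1995), 603--676.

\bibitem{Led} M. Ledoux, \emph{The Concentration of Measure Phenomenon}, American Mathematical Society, Providence, 2001.

\bibitem{OAI} OpenAI, \emph{Nonuniqueness for the periodic hard-sphere Boltzmann equation}, preprint, 2026, github.com/openai/math.

\bibitem{PY} C. Piernot, K. Ying, \emph{Central limit theorem for the Allen--Cahn equation with supercritical random initial conditions}, arXiv:2604.08623.

\bibitem{Saf} P. G. Saffman, \emph{The large-scale structure of homogeneous turbulence}, J. Fluid Mech. \textbf{27} (1967), 581--593.

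\bibitem{Uk} S. Ukai, \emph{On the existence of global solutions of mixed problem for non-linear Boltzmann equation}, Proc. Japan Acad. \textbf{50} (1974), 179--184.

\bibitem{UY} S. Ukai, T. Yang, \emph{The Boltzmann equation in the space $L^2\cap L^\infty_\beta$: global and time-periodic solutions}, Anal. Appl. \textbf{4} (2006), 263--310.

\bibitem{Vid} I. Vidav, \emph{Spectra of perturbed semigroups with applications to transport theory}, J. Math. Anal. Appl. \textbf{30} (1970), 264--279.

\end{thebibliography}
\end{document}
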